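\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{natbib}
\usepackage{hyperref}
\bibpunct[, ]{(}{)}{;}{a}{}{,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
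\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ehr}{ehr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Smoothness of the limiting eigenvalue distributions of random Toeplitz and Hankel matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the limiting eigenvalue distribution of random symmetric Toeplitz matrices has an infinitely differentiable density. For random Hankel matrices we prove that the limit has a bounded density, which is infinitely differentiable away from the origin and not differentiable at the origin. This settles the smoothness question of \citet{BDJ} for both ensembles. The main tool is an extrapolation in $1/n$ from finite matrices, made possible by Ehrhart reciprocity.
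\end{abstract}

\section{Introduction}

Let $(a_j)_{j\ge0}$ be i.i.d.\ real random variables of variance one, and form the Toeplitz and Hankel matrices
\[
\bT_n=((a_{|j-k|}))_{0\le j,k<n},\qquad \bH_n=((a_{j+k}))_{0\le j,k<n}.
\]
Write $\mu(\bX)$ for the empirical eigenvalue distribution of a Hermitian matrix $\bX$. \citet*{BDJ} proved that $\mu(n^{-1/2}\bT_n)$ and $\mu(n^{-1/2}\bH_n)$ converge almost surely to symmetric laws $\gamma_T$ and $\gamma_H$, which are the same for every distribution of $a_0$; see also \citet{HM} for the Toeplitz case. On the evidence of simulations, their Remark 1.1 proposes that both laws have smooth densities. \citet{SV11} showed that $\gamma_T$ has a density bounded by $8$. They left open whether $\gamma_H$ has a density at all, and \citet{BV} still list this as open. We show that the proposal is right for $\gamma_T$, and that for $\gamma_H$ it fails at exactly one point.

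\begin{theorem}\label{thm:T}
The measure $\gamma_T$ has a density $f\in C^\infty(\R)$, and $f\le 1/\sqrt\pi$. Moreover $f$ is of Gevrey class $3/2$: for each compact interval $\cI$ there is a constant $C$ such that $\sup_{\cI}|f^{(r)}|\le C^{r+1}(r!)^{3/2}$ for all $r\ge0$.
\end{theorem}

\begin{theorem}\label{thm:H}
The measure $\gamma_H$ has a density which is bounded by $2$ and is $C^\infty$ on $\R\setminus\{0\}$. At the origin,
\begin{equation}\label{eq:origin}
\liminf_{\eps\downarrow0}\frac{\gamma_H([-\eps,\eps])}{\eps}=0,\qquad
\limsup_{\eps\downarrow0}\frac{\gamma_H([-\eps,\eps])}{\eps^2}>0 .
\end{equation}
In particular, no version of the density is differentiable at $0$.
\end{theorem}

Like \citet{SV11,SV13}, we work with a Gaussian diagonal matrix compressed by a Fourier projection. The density bounds come from spectral averaging in the manner of \citet{Wegner}. For smoothness, we expand the logarithmic potential in the traces of powers of a contraction. A shift of contours, a classical device for the Anderson model \citep{CFS}, bounds the $k$th trace by $Ce^{-ak^2/n}$. This is useless as $n\to\infty$. But the trace is also an even polynomial in $1/n$ of degree at most $k$, and this forces its limit to be small.

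The idea of exploiting polynomial dependence on $1/n$ comes from the work of \citet{CGTV} on strong convergence. Interpolation from the points $1/n$ and the symmetry $n\to-n$ are used in that setting by \citet{CGV}. Ehrhart reciprocity has been applied to modular flows by \citet{BS} and to random unitary matrices by \citet{AEN}. The singularity of $\gamma_H$ has a different source, namely the low displacement rank of the inverse of a Toeplitz matrix \citep[see][]{HR}.

We do not know whether the density of $\gamma_T$ is real analytic. Nor do we decide whether the density of $\gamma_H$ is bimodal, or continuous at $0$. If it is continuous there, it vanishes there by \eqref{eq:origin}.

\section{A circulant model for the two laws}

Below, $c$ and $C$ are positive constants which may change from line to line. Put $N=2n$ and $\omega=e^{2\pi i/N}$, and define
\[
\bV(j,p)=N^{-1/2}\exp\Big(\frac{2\pi i j}{N}\Big(p-\frac{n-1}2\Big)\Big),\qquad 0\le j<N,\quad 0\le p<n .
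\]
Then $\bV$ is an isometry and $\bP=\bV\bV^*$ is a real symmetric projection with diagonal entries $1/2$. Let $\bQ=\bI-\bP$. For $\bD=\diag(d_0,\dots,d_{N-1})$, the matrix $\bA=\bV^*\bD\bV$ has entries $N^{-1}\sum_jd_j\omega^{j(p'-p)}$, so it is the $n\times n$ corner of a circulant matrix. We take the $d_j$ to be i.i.d., in one of two ways.

In the \emph{Toeplitz case}, $d_j$ is a centered real Gaussian of variance $2$. We set $m=1$, $\cD_j=d_j$, $\bM=\bA$ and $\gamma=\gamma_T$. In the \emph{Hankel case}, $\Re d_j$ and $\Im d_j$ are independent standard Gaussians. We set $m=2$, $\gamma=\gamma_H$ and
\[
\cD_j=\begin{pmatrix}0&d_j\\ \bar d_j&0\end{pmatrix},\qquad
\bM=\begin{pmatrix}0&\bA\\ \bA^*&0\end{pmatrix}.
\]
In both cases $\bM=\bV^*\cD\bV$ up to the order of coordinates, where $\cD$ is block diagonal with blocks $\cD_j$. When they multiply such block matrices, $\bV,\bP,\bQ$ are understood to be tensored with $\bI_m$.

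\begin{lemma}\label{lem:model}
In both cases $\E\mu(\bM)\to\gamma$ weakly and with all moments.
\end{lemma}

\begin{proof}
By \citet[Sections 3.2 and 3.3]{BDJ}, $\gamma$ is determined by its moments, and its $2k$th moment is a sum over the pairings of $\{1,\dots,2k\}$. A pairing contributes the $(k+1)$-dimensional volume of the set of $x\in[0,1]^{\{0,\dots,2k\}}$ with $x_0=x_{2k}$ which satisfy one equation for each pair $\{i,j\}$. The equation is $x_i-x_{i-1}+x_j-x_{j-1}=0$ for $\gamma_T$, and $x_i+x_{i-1}=x_j+x_{j-1}$ for $\gamma_H$.

In the Toeplitz case $\E\bA(p,p')\bA(q,q')=n^{-1}1\{p-p'+q-q'=0\}$, so Wick's formula gives Riemann sums for these volumes. In the Hankel case, reversing the columns of $\bA$ gives a Hankel matrix built from i.i.d.\ complex Gaussians of variance $1/n$. Wick's formula now gives only the pairings which match odd with even positions. The others have volume zero, since for them $x_{2k}-x_0=\sum_i(-1)^i(x_i+x_{i-1})=0$ is an additional constraint. Odd moments vanish in both cases.
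\end{proof}

For $\Im z>0$, let $\bF_j$ be the $j$th diagonal $m\times m$ block of $\bV(\bM-z)^{-1}\bV^*$. The resolvent identity gives
\begin{equation}\label{eq:block}
\Tr(\bM-z)^{-1}=\sum_j\Tr\bF_j,\qquad \bF_j=(\cD_j-\Sigma_j)^{-1},
\end{equation}
where $\Sigma_j$ does not depend on $d_j$ and $\Im\Sigma_j$ is positive definite.

In the Hankel case there is an extra symmetry. In a real orthonormal basis of the range of $\bP$ we have $\bA=\sum_jd_j\bv_j\bv_j^T$, with real vectors $\bv_j$ such that $\sum_j\bv_j\bv_j^T=\bI$ and $\|\bv_j\|^2=1/2$. More generally, let $\bX=\bX_0+d\,\bv\bv^T$, where $\bX_0=\bX_0^T$ and $\bv\ne0$ is real. Form the block $\bF$ and the matrix $\Sigma$ as above, with $\bX,\bv$ in place of $\bA,\bv_j$. Since $\bX^*\bX=(\bX\bX^*)^T$, the two diagonal entries of $\bF$ agree, and hence so do those of $\Sigma$. At $z=i\eta$ they are imaginary and the off-diagonal entries are conjugate. Thus there are $\alpha>0$ and $\sigma\in\mathbb C$, not depending on $d$, such that
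\begin{equation}\label{eq:rho}
\begin{split}
\rho:=\eta\,\bv^T(\bX^*\bX+\eta^2)^{-1}\bv&=\frac{\alpha}{\alpha^2+|d-\sigma|^2},\\
|\bv^T(\bX^*\bX+\eta^2)^{-1}\bX^*\bv|&=\frac{|d-\sigma|}{\alpha^2+|d-\sigma|^2}.
\end{split}
\end{equation}

\begin{lemma}\label{lem:bounded}
The laws $\gamma_T$ and $\gamma_H$ have densities bounded by $1/\sqrt\pi$ and $2$, respectively.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:model} and Stieltjes inversion, it suffices to bound the quantity $(\pi mn)^{-1}\E\Im\Tr(\bM-z)^{-1}$ by these numbers. We condition on $\Sigma_j$ in \eqref{eq:block}. In the Toeplitz case $\pi^{-1}\E\Im\bF_j$ is a Poisson integral of the density of $d_j$. It is therefore at most $1/(2\sqrt\pi)$, and there are $2n$ terms.

In the Hankel case write $\Sigma_j=\bS+i\bS'$, where $\bS,\bS'$ are Hermitian and each has equal diagonal entries. Choose $\eps>0$ with $\bS'\ge\eps$. The function
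\[
\tau\mapsto\pi^{-1}\E\Im\Tr\big(\cD_j-\bS-\tau(\bS'-\eps)-i\eps\big)^{-1}
\]
is bounded and harmonic on the closed upper half-plane. For real $\tau$ it is a Poisson integral of the mean density of two eigenvalues of the form $s\pm|d_j-\sigma|$. This density is the integral of the planar Gaussian density over a circle. Bounding arc length by $|dx|+|dy|$ shows that it is at most $4/\sqrt{2\pi}<2$. The maximum principle gives the same bound at $\tau=i$.
\end{proof}

\section{Proof of the Toeplitz theorem}

Until Lemma~\ref{lem:keyT} we treat both cases together. For $\Im z\ge-1/2$ let
\[
\bY=z-\cD,\qquad \bU=(\bY-i)(\bY+i)^{-1},\qquad \bZ=\tfrac12\big(\bI-\bU(\bP-\bQ)\big),
\]
and put $c_{k,n}(z)=(mN)^{-1}\E\Tr\bZ^k$. Since $\bP-\bQ$ is unitary, $\|\bZ\|\le(1+\|\bU\|)/2$. Hence
\begin{equation}\label{eq:trivial}
|c_{k,n}(z)|\le e^{2k\max(0,-\Im z)} .
\end{equation}
We will also use the identity
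\begin{equation}\label{eq:IZ}
\bI-\bZ=(\bY+i)^{-1}(\bY\bP+i\bQ).
\end{equation}

\begin{lemma}\label{lem:poly}
Let the $d_j$ be i.i.d.\ with any law, real if $m=1$. For fixed $k$ and $z$ there is an even polynomial $R$ of degree at most $k$ such that $c_{k,n}(z)=R(1/n)$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Expand the $k$th power of $\bZ=(\bI+\bU)/2-\bU\bP$. Apart from a term whose normalized expected trace is independent of $n$, we get traces $\Tr(\bX^{(1)}\bP\cdots\bX^{(l)}\bP)$ with $1\le l\le k$. Here $\bX^{(e)}$ is block diagonal, and its $j$th block is a fixed bounded function of $d_j$. The number $\E\Tr(\bX^{(1)}_{j_1}\cdots\bX^{(l)}_{j_l})$ depends only on which indices coincide. By M\"obius inversion, it is therefore enough to prove the claim for
\begin{equation}\label{eq:graph}
\frac1N\sum_j\prod_{e=1}^l\bP(j_e,j_{e+1}),\qquad j_{l+1}=j_1,
\end{equation}
where $j$ runs over the sequences which are constant on the blocks of a given partition of $\{1,\dots,l\}$.

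Let the $v$ blocks be the vertices of a directed graph, with an edge from the block of $e$ to the block of $e+1$ for each $e$ modulo $l$. The graph is connected and Eulerian. So its incidence matrix $\partial$, which is totally unimodular, has rank $v-1$ and satisfies $\partial\bone=0$. Put $\Delta=l-v+1\le k$. Inserting the definition of $\bP$ and summing over $j$ turns \eqref{eq:graph} into
\[
(2n)^{-\Delta}\sum_{b\in\mathbb Z^v}L_b(n),\qquad L_b(n)=\#\{p\in\{0,\dots,n-1\}^l:\partial p=2nb\}.
\]
If $\Pi=\{p\in[0,1]^l:\partial p=2b\}$ misses the open cube, then $L_b\equiv0$, because we may translate by a small multiple of $\bone$. This leaves finitely many $b$. For these, $\Pi$ is a lattice polytope of dimension $\Delta$, by total unimodularity. Its image $\bar\Pi$ in $\R^l/\R\bone$ is a lattice polytope of dimension $\Delta-1$.

The Ehrhart--Macdonald theorem \citep[Chapters 3 and 4]{BR} states that the number $\ehr_\Pi(n)$ of lattice points in $n\Pi$ is a polynomial of degree $\dim\Pi$, and that $\ehr_\Pi(-n)=(-1)^{\dim\Pi}\ehr_{\Pi^\circ}(n)$, where $\Pi^\circ$ is the relative interior. A lattice line $p+\mathbb Z\bone$ with $o=\max p-\min p\le n$ has $n+1-o$ points in $[0,n]^l$, $n-o$ points in $[0,n)^l$, and $(n-1-o)_+$ points in $(0,n)^l$. Consequently
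\[
L_b(n)=\ehr_\Pi(n)-\ehr_{\bar\Pi}(n)=\ehr_{\Pi^\circ}(n)+\ehr_{\bar\Pi^\circ}(n).
\]
So $L_b$ is a polynomial of degree at most $\Delta$, and $L_b(-n)=(-1)^\Delta L_b(n)$.
\end{proof}

In particular the limit $c_k(z)=\lim_nc_{k,n}(z)$ exists. It is holomorphic for $\Im z>-1/2$ and obeys \eqref{eq:trivial}. The next lemma reduces smoothness to the decay of $c_k$ on the real axis.

\begin{lemma}\label{lem:series}
Let $\cI$ be an open interval. If $\sup_{\cI}|c_k|=O(k^{-q})$ for every $q$, then $\gamma$ has a $C^\infty$ density on $\cI$. If $\sup_{\cI}|c_k|\le Ce^{-ck^{2/3}}$, then this density is of Gevrey class $3/2$ on $\cI$.
\end{lemma}

\begin{proof}
We first show that, for $\Im z>0$,
\begin{equation}\label{eq:series}
\frac12\int\log|z-x|\,\gamma(dx)=\frac1m\E\log|\det(z+i-\cD_0)|-\Re\sum_{k\ge1}\frac{c_k(z)}k .
\end{equation}
By \eqref{eq:IZ}, $|\det(z-\bM)|=|\det(\bY+i)|\,|\det(\bI-\bZ)|$. For $|\zeta|\le1$ and $\zeta\ne1$, summation by parts gives
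\[
\Big|\log(1-\zeta)+\sum_{k\le K}\frac{\zeta^k}k\Big|\le\frac2{K|1-\zeta|}.
\]
By Weyl's inequality, the sum of $|1-\zeta|^{-1}$ over the eigenvalues of $\bZ$ is at most the trace norm of $(\bI-\bZ)^{-1}$. Now
\[
(\bY\bP+i\bQ)^{-1}=(\bI+i\bQ\bY)\bV(z-\bM)^{-1}\bV^*-i\bQ,
\]
so by \eqref{eq:IZ} and the Cauchy--Schwarz inequality this trace norm is at most $C_z(N+\|\cD\|_{\HS}^2)$. Take expectations, divide by $mN$, and let first $n$ and then $K$ tend to infinity. This proves \eqref{eq:series}.

Suppose that $|c_k|\le\eps_k\le1$ on $[E-\delta,E+\delta]\subset\cI$, where $\delta<1/2$. Apply the two-constants theorem in the upper and lower half-discs on this segment, using \eqref{eq:trivial}. For an absolute constant $\kappa>0$ it gives
\[
|c_k(z)|\le\eps_k^\kappa\, e^{2k\max(0,-\Im z)},\qquad |z-E|\le\delta/2 .
\]
By Cauchy's estimate, if $|z-E|\le\delta/4$, $\Im z\ge0$ and $0<h\le\delta/4$, then
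\[
|c_k^{(r)}(z)|\le r!\,h^{-r}e^{2kh}\eps_k^\kappa .
\]
Under the first hypothesis take $h=\delta/(4k)$. Then every derivative of $\sum_kc_k/k$ is bounded up to the real axis near $E$. Under the second take $h=c'k^{-1/3}$ with $c'$ small. Then the $r$th derivative is at most $C^{r+1}r!\sum_kk^{r/3}e^{-ck^{2/3}}\le C^{r+1}(r!)^{3/2}$. The first term on the right of \eqref{eq:series} is harmonic for $\Im z>-1$. The density is $1/\pi$ times the normal derivative of $\int\log|z-x|\gamma(dx)$ at the real axis, so both claims follow.
\end{proof}

The following key lemma bounds $c_{k,n}$ for moderate $n$.

\begin{lemma}\label{lem:keyT}
In the Toeplitz case, for each compact interval $\cI$ there are $a,C>0$ such that
\[
|c_{k,n}(E)|\le Ce^{-ak^2/n}\qquad\text{for } E\in\cI,\quad k^{4/3}\le n\le k^2 .
\]
\end{lemma}

\begin{proof}
As a function of the $d_j$, the quantity $N^{-1}\Tr\bZ^k$ is holomorphic and bounded by $1$ on $\{\Im d_j\le0\text{ for all }j\}$. Let $0<\eta\le1/4$. Move each Gaussian integral to the contour
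\[
d_j=x_j-i\eta\theta(x_j),\qquad \theta(x)=1+\min\big(x^2,(4\eta)^{-2}\big).
\]
The new weight of each variable has modulus
\[
(4\pi)^{-1/2}e^{-x^2/4}\,e^{\eta^2\theta(x)^2/4}\big(1+\eta^2\theta'(x)^2\big)^{1/2}.
\]
We have $\theta\le1+x^2$ and $\eta^2\theta\le1/8$. So this weight has total mass at most $1+C\eta^2$, and mass at most $Ce^{-c/\eta^2}$ on $\{|x|>1/(4\eta)\}$. If $|x_j|\le1/(4\eta)$, then
\[
1-|\bU(j,j)|^2=\frac{4\eta(1+x_j^2)}{|E-x_j+i+i\eta(1+x_j^2)|^2}\ge c\eta .
\]
When this holds for all $j$, we get $\|\bZ\|\le e^{-c\eta}$. Therefore
\[
|c_{k,n}(E)|\le e^{Cn\eta^2}\big(e^{-ck\eta}+Cn\,e^{-c/\eta^2}\big).
\]
Take $\eta=\eps k/n$ with $\eps$ a small constant. The claim follows because $n\le k^2$ and $n^2/k^2\ge k^{2/3}\ge k^2/n$.
\end{proof}

We pass to $n=\infty$ by the following fact about polynomials, which is proved in the appendix.

\begin{proposition}\label{prop:extra}
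For each $a\in(0,1]$ there are $c,C>0$ with the following property. Let $1\le B\le k$, and let $R$ be an even complex polynomial of degree at most $k$ such that
\[
|R(1/n)|\le1\quad(n\ge1),\qquad |R(1/n)|\le e^{-ak^2/n}\quad(k^2/B\le n\le k^2).
\]
Then $|R(0)|\le Ce^{-cB}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
By \eqref{eq:trivial} and Lemmas~\ref{lem:poly} and~\ref{lem:keyT}, Proposition~\ref{prop:extra} applies with $B=k^{2/3}$ to a fixed multiple of the polynomial representing $c_{k,n}(E)$. Hence $|c_k(E)|\le Ce^{-ck^{2/3}}$ uniformly on compact intervals. Now use Lemmas~\ref{lem:series} and~\ref{lem:bounded}.
\end{proof}

\section{The Hankel law away from the origin}

From now on we are in the Hankel case. The blocks $\cD_j$ are traceless, so they cannot be translated in the direction of the identity. We use a complex dilation instead \citep[cf.][]{AC}. Its angle has to be larger where $|d_j|$ is large, and yet nearly commute with $\bP$. The next proposition supplies such an angle. Its proof, in the appendix, is a variant of the logarithmic construction of BMO functions of \citet{CR}.

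\begin{proposition}\label{prop:profile}
There is a $C^1$ map $\lambda\mapsto h$ from $[1,\infty)^N$ to $\R^N$ such that, with absolute constants,
\begin{gather*}
c\log\lambda_j\le h_j\le\log(2N\max\lambda),\qquad \|\bQ\diag(h)\bP\|\le\pi,\\
\sum_jh_j^4\le C\sum_j\lambda_j^2,\qquad \sum_i|\partial h_i/\partial\lambda_j|^2\le2 .
\end{gather*}
\end{proposition}

\begin{lemma}\label{lem:keyH}
For each compact interval $\cI\subset(0,\infty)$ and each $q\ge1$, we have $\sup_{\cI}|c_k|=O(k^{1-q})$.
\end{lemma}

\begin{proof}
Constants may depend on $\cI$ and $q$. We take $z=E\in\cI$ and $k$ large.

\emph{Truncation.} The variables $x_j=|d_j|^2/2$ are standard exponentials, independent of the arguments of the $d_j$. Let $r=\lceil\log_2k\rceil+1$ and $T=2^qr$. Independently for each $j$, replace $d_j$ by $0$ with conditional probability $1-e^{-(x_j/T)^r}$. The new law $\nu$ of $x_j$ has density $\exp(-x-(x/T)^r)$ on $(0,\infty)$ and an atom at $0$ of mass at most $r!/T^r\le k^{-q}$. Each replacement changes $\bZ$ by at most $2$ in trace norm. So $c_{k,n}$ differs by at most $k^{1-q}$ from its analogue $\tilde c_{k,n}$ for the new law. By Lemma~\ref{lem:poly} and Proposition~\ref{prop:extra} with $B=\sqrt k$, it suffices to show that
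\begin{equation}\label{eq:goalH}
|\tilde c_{k,n}(E)|\le Ce^{-ak^2/n},\qquad k^{3/2}\le n\le k^2 .
\end{equation}

\emph{The contour.} Let $\eta=\eps k/n\le k^{-1/2}$, where the constant $\eps\le1$ is chosen last. Put $\vartheta=2^{-q}/20$ and
\[
\lambda(x)=\exp\big(2\vartheta T\tanh(x/2T)\big).
\]
Then $\lambda(x)\le\min(e^{\vartheta x},k^{1/4})$ and $0\le\lambda'\le\lambda$, and $\log\lambda(x)\ge\vartheta x/2$ for $x\le2T$. Apply Proposition~\ref{prop:profile} to $\lambda_j=\lambda(x_j)$. Set $g_j=\Lambda+h_j$ and $y_j=\eta g_j$, with a constant $\Lambda\ge1$ to be fixed below. Then $\eta\le y_j\le\delta:=C\eta\log k$.

Fix the arguments of the $d_j$ and the set of $j$ with $x_j=0$. In the remaining variables $\log x_j$, move the integration to the contour $\log x_j-2iy_j$. This multiplies $\cD_j$ by $e^{-iy_j}$. For small real $y$, the eigenvalues $Y=E\pm|d_j|e^{-iy}$ of a block of $\bY$ satisfy $|Y+i|\ge c(1+|d_j|)$ and $|\Im Y|\le|d_jy|$. Since the blocks are normal,
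\begin{equation}\label{eq:Ubound}
\|\bU\|\le1+C\max_j|y_j| .
\end{equation}
The integrand is thus holomorphic and exponentially decaying in the region where all $|\Im\log x_j|<c/r$. The $y_j$ have bounded derivatives in the variables $\log x_j$, so Stokes' theorem justifies the move.

For a real matrix $\bX$ we have $|\det(\bI+i\bX)|\le\exp(\|\bX\|_{\HS}^2/2)$, by the inequality of the means applied to the squared singular values. Hence the Jacobian has modulus at most $\exp(4\eta^2\sum_jx_j^2\lambda_j^2)$. The modulus of the $j$th density grows by a factor of at most $\exp(2y_j^2(x_j+r^2(x_j/T)^r))$. Use $2g_j^2x_j\le g_j^4+x_j^2$, $g_j\le Cr$ and $\sum g_j^4\le C\sum\lambda_j^2$. The modulus of the new measure is then at most
\[
\prod_je^{C\eta^2W(x_j)}\,\nu(dx_j),\qquad W(x)=(1+x^2)\lambda(x)^2+r^4(x/T)^r .
\]
For large $k$ we have $C\eta^2W(x)\le1+\frac12(x/T)^r$ for all $x\ge0$. Also $\int_0^\infty We^{-x}dx\le C$. From $e^u\le1+ue^u$ and $2^{r-1}\ge k$ we obtain
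\begin{equation}\label{eq:cost}
\int e^{C\eta^2W}d\nu\le1+C'\eta^2,\qquad \int_{x>2T}e^{C\eta^2W}d\nu\le e^{1-k}.
\end{equation}

\emph{The spectral radius.} We claim that on the contour, if all $x_j\le2T$, every eigenvalue $\zeta$ of $\bZ$ satisfies $|\zeta|\le e^{-c\eta}$. Since $1-2\zeta$ is an eigenvalue of $\bU(\bP-\bQ)$, \eqref{eq:Ubound} gives $|\zeta|^2+|1-\zeta|^2\le1+C\delta$. So either $|\zeta|^2\le1-\delta$, and we are done, or $\beta=(1-\zeta)/\zeta$ is $O(\sqrt\delta)$. In the latter case let $\psi$ be a unit eigenvector, and put $u=\bP\psi$, $v=\bQ\psi$ and $\phi=u-\beta v$. By \eqref{eq:IZ}, the eigenvalue equation reads
\begin{equation}\label{eq:eigen}
\bY\phi=i(\beta u-v).
\end{equation}
In particular $\|u\|=\|\phi\|+O(\sqrt\delta)$ and $\|v\|=\|\bY\phi\|+O(\sqrt\delta)$.

Regard $y$ and $g$ as diagonal matrices. Then $e^{iy}\bY=Ee^{iy}-\cD$, with the undilated Hermitian matrix $\cD$. Multiply \eqref{eq:eigen} by $e^{iy}$, pair with $\phi$, and take imaginary parts. This gives
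\begin{align*}
E\langle(\sin y)\phi,\phi\rangle&=\Re\langle e^{iy}(\beta u-v),u-\beta v\rangle\\
&\le\Re\beta+\eta|\langle gv,u\rangle|+O(\delta^{3/2}).
\end{align*}
By Proposition~\ref{prop:profile}, $|\langle gv,u\rangle|\le\pi\|u\|\|v\|$. Since $\delta^{3/2}=o(\eta)$,
\[
\eta^{-1}\Re\beta\ge E\langle g\phi,\phi\rangle-\pi\|\phi\|\|\bY\phi\|-o(1).
\]
Now $g_j\ge\Lambda+cx_j$, while the $j$th block of $\bY$ satisfies $\|\bY_j\|^2\le2E^2+4x_j$. So we can choose first $c_1>0$ and then $\Lambda$, depending only on $\cI$ and $q$, such that
\[
Eg_j\ge2c_1\|\bY_j\|^2+c_1+\pi^2/(4c_1).
\]
It follows that $\eta^{-1}\Re\beta\ge c_1(\|\phi\|^2+\|\bY\phi\|^2)-o(1)=c_1-o(1)$. As $|\zeta|=1/|1+\beta|$, the claim is proved.

Combining the claim with \eqref{eq:Ubound} and \eqref{eq:cost}, we get
\[
|\tilde c_{k,n}(E)|\le e^{Cn\eta^2}\big(e^{-ck\eta}+Ne^{1-k+Ck\delta}\big).
\]
For small $\eps$ this implies \eqref{eq:goalH}.
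\end{proof}

\section{The Hankel law at the origin}

We begin with the second half of \eqref{eq:origin}.

\begin{lemma}\label{lem:lower}
For all small $\eta>0$, $\int(x^2+\eta^2)^{-1}\gamma_H(dx)\ge c\log(1/\eta)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:rho} with $\bX=\bA$ and $\bv=\bv_j$, and call the resulting quantities $\rho_j,\alpha_j,\sigma_j$. We have $\rho_j\le1/(2\eta)$ for every value of $d_j$, so $\alpha_j\ge2\eta$. Writing the last factor $\bA$ as $\sum_jd_j\bv_j\bv_j^T$, we get
\[
\E\Tr\big((\bA^*\bA+\eta^2)^{-1}\bA^*\bA\big)\le\sum_j\E\frac{|d_j|}{(\alpha_j^2+|d_j-\sigma_j|^2)^{1/2}}\le\sum_j\E\frac{C}{1+\alpha_j+|\sigma_j|}.
\]
By Lemma~\ref{lem:model}, the left side is at least $cn$ for large $n$, with $c$ independent of $\eta\le1$. So for a suitable absolute constant $K$, the expected number of $j$ with $\alpha_j+|\sigma_j|\le K$ is at least $cn$. For such $j$, the average of $\rho_j$ over $d_j$ is at least $c\alpha_j\log(1+\alpha_j^{-2})\ge c\eta\log(1/\eta)$. Since $\sum_j\rho_j=\eta\Tr(\bA^*\bA+\eta^2)^{-1}$, the lemma follows on letting $n\to\infty$.
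\end{proof}

For the first half we count the large singular values of $\bG=\bV\bA^{-1}\bV^*$. This matrix exists almost surely, and $\bG=\bG^T$. Write $\bG_{JJ'}$ for its submatrices and $s_1\ge s_2\ge\cdots$ for singular values. A cyclic shift with one sign change commutes with $\bP$. So, up to signs, the law of $\bG$ is invariant under cyclic shifts of the indices.

\begin{lemma}\label{lem:G}
The matrix $(((\omega^j-\omega^{j'})\bG(j,j')))$ has rank at most $2$. If $|J|\le n$ and $\cN_J(t)$ is the number of singular values of $\bG_{JJ}$ which are at least $t$, then
\begin{equation}\label{eq:count}
\E\,\cN_J(t)^2\le2|J|^2/t^2 .
\end{equation}
Consequently, for $n\ge2$,
\begin{equation}\label{eq:moments}
\E\sum_{s_i<t}s_i(\bG_{JJ})^2\le Ct|J|,\qquad \E\|\bG_{JJ}\|_{\HS}\le C|J|,\qquad \E|\bG(j,j')|^{3/2}\le C .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega=\diag(\omega^j)$. It shifts frequencies by one, so $[\Omega,\bP]$ has rank at most $2$. From $\bG=\bP(\bD\bP+\bQ)^{-1}$ we get
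\[
[\Omega,\bG]=\big(\bI-\bG(\bD-\bI)\big)[\Omega,\bP](\bD\bP+\bQ)^{-1},
\]
which proves the first claim.

Any $n$ rows of $\bV$ are linearly independent. So the rational function $\det\bG_{JJ}$ is nonzero at $\bD=\bI$, and $\bX=\bG_{JJ}^{-1}$ exists almost surely. By the resolvent identity, the symmetric matrix $\bX-\bD_{JJ}$ does not depend on $(d_j)_{j\in J}$. Apply \eqref{eq:rho} to $\bX$, with $\eta=1/t$ and $\bv$ the $j$th coordinate vector. The resulting $\rho_j$ satisfies
\begin{equation}\label{eq:rho2}
\E\rho_j^2\le\frac1{2\pi}\int_{\mathbb C}\frac{\alpha^2\,d^2w}{(\alpha^2+|w|^2)^2}=\frac12 .
\end{equation}
Since $\cN_J(t)\le(2/t)\sum_{j\in J}\rho_j$, we get \eqref{eq:count}. The first bound in \eqref{eq:moments} follows by integrating $\E\cN_J(t)\le\sqrt2|J|/t$. Integrating $\E\cN_J(t)\le2|J|^2/t^2$ gives $\E\sum_{s_i\ge|J|}s_i\le4|J|$, and the second bound follows. The third is a consequence of \eqref{eq:count} with $|J|\le2$.
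\end{proof}

The key point is that at suitable scales $\bG$ is locally close to rank one.

\begin{lemma}\label{lem:rankone}
There is a sequence of pairs $(\ell,N)$ of powers of two, with $\ell\to\infty$ and $N\ge8\ell$, along which the following hold. The distribution functions of $\E\mu(\bM)$ and $\gamma_H$ differ by at most $1/\ell$, and $s_2(\bG_{JJ})/\ell\to0$ in probability for $J=\{0,\dots,2\ell-1\}$.
\end{lemma}

\begin{proof}
\emph{A scaling limit.} Let $L\to\infty$ through powers of two. By Lemmas~\ref{lem:model} and~\ref{lem:bounded}, we can choose powers of two $N=N(L)\ge L^2$ for which the two distribution functions differ by at most $1/L$. An antisymmetric matrix of rank at most $2$ is a matrix of $2\times2$ determinants. So by Lemma~\ref{lem:G} there are $\Phi_j\in\mathbb C^2$ with
\[
\det(\Phi_j,\Phi_{j'})=\frac N{\pi L}\sin\Big(\frac{\pi(j-j')}N\Big)\bG(j,j'),\qquad 0\le j,j'<L .
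\]
After applying an element of $SL_2(\mathbb C)$, we may assume that $\sum_j\Phi_j\Phi_j^*$ is a multiple of the identity. (If all the determinants vanish, take $\Phi_j=0$.) By the Cauchy--Binet formula,
\[
\Big(\frac12\sum_j\|\Phi_j\|^2\Big)^2=\sum_{j<j'}|\det(\Phi_j,\Phi_{j'})|^2\le\sum_{j,j'<L}|\bG(j,j')|^2 .
\]
By \eqref{eq:moments}, the random measures $L^{-1}\sum_j\delta_{(j/L,\Phi_j)}$ are therefore tight. Pass to a subsequence converging in law to a random measure $dx\,\Theta_x(d\Phi)$ on $[0,1]\times\mathbb C^2$. Put $\Theta_x=\delta_0$ for $x\notin[0,1]$.

Given $\Theta$, sample $\Phi(x)$ from $\Theta_x$, independently at distinct points $x$, and let
\[
\Gamma(x,x')=\frac{\det(\Phi(x),\Phi(x'))}{x-x'} .
\]
This is the limiting version of $\bG(j,j')$. By \eqref{eq:moments} and Fatou's lemma, $\E|\Gamma(x,x')|^{3/2}\le C$ for almost all $(x,x')$. Apply an independent uniform element of $SU(2)$ to all the vectors. We may then assume that, almost surely, either $\Phi(x)=0$ or $\Phi(x)=\phi(x)(1,u(x))$ with $\phi(x)\ne0$. We put $\phi(x)=0$ in the first case. Where $\phi$ is nonzero,
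\begin{equation}\label{eq:quotient}
\Gamma(x,x')=-\phi(x)\phi(x')\,u[x,x'],\qquad u[x,x']=\frac{u(x)-u(x')}{x-x'} .
\end{equation}

\emph{The function $u$ is nearly affine at most scales.} Fix $\delta>0$. Let $\chi_x$ be the indicator of $|\phi(x)|\ge\delta$, and let $q(x)=\E(\chi_x\mid\Theta)$. Put $\Psi(w)=(1+|w|^2)^{1/2}$ and
\[
e(h)=\int\E\big[q(x)\chi_x\chi_{x+h}\Psi(u[x,x+h])\big]\,dx .
\]
By \eqref{eq:quotient}, $e$ is essentially bounded. For $0<t<1$ write $x'=x+th$ and $x''=x+h$. Then $u[x,x'']=tu[x,x']+(1-t)u[x',x'']$, so by convexity
\[
\Delta(h,t):=\int\E\,\chi_x\chi_{x'}\chi_{x''}\Big(t\Psi(u[x,x'])+(1-t)\Psi(u[x',x''])-\Psi(u[x,x''])\Big)dx
\]
is nonnegative. In each of the three terms, average out the indicator of the unused point. This produces a translate of $q$, and $\E\int|q(x+s)-q(x)|^3dx\to0$ as $s\to0$. By H\"older's inequality, for almost all $(h,t)$,
\[
\Delta(h,t)=te(th)+(1-t)e((1-t)h)-e(h)+o(1),
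\]
where the error tends to $0$ with $h$, uniformly in $t$. The terms involving $e$ telescope when integrated against $dh/h$. Hence the bounded function
\[
\bar\Delta(h)=\int_0^1\!\!\int_0^1\Delta(sh,t)\,dt\,ds
\]
satisfies $\int_{h_0}^1\bar\Delta(h)\,dh/h=o(\log(1/h_0))$ as $h_0\to0$. So there is a sequence $h\to0$ along which $\bar\Delta(h)\to0$ simultaneously for $\delta=1,\frac12,\frac13,\dots$

Along this sequence, choose $x$ uniformly in $[0,1-h]$ and then $x_1,\dots,x_4$ independently and uniformly in $[x,x+h]$. On the event that all $|\phi(x_i)|\ge\delta$, the six quotients $u[x_i,x_{i'}]$ are tight. By the strict convexity of $\Psi$, applied to each triple of points, their differences tend to $0$ in probability on this event. The $\phi(x_i)$ are tight, and the probability that $0<|\phi(x_i)|<\delta$ tends to $0$ with $\delta$, uniformly in $h\le1/2$. Thus \eqref{eq:quotient} gives
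\[
\Gamma(x_1,x_3)\Gamma(x_2,x_4)-\Gamma(x_1,x_4)\Gamma(x_2,x_3)\to0\quad\text{in probability.}
\]
For fixed $h$, this minor is the limit in law, as $L\to\infty$, of the corresponding minor of $\bG$. Take a diagonal sequence with $hL\to\infty$, and let $\ell$ be a power of two with $hL/8<\ell\le hL/4$. By shift invariance, a uniformly chosen $2\times2$ minor of $\bG_{JJ}$, where $J=\{0,\dots,2\ell-1\}$, tends to $0$ in probability.

\emph{Uniform integrability.} Write $\bG_{JJ}=\bG'+\bG''$, where $\bG'$ carries the singular values which are at least $t=\ell/K$. By \eqref{eq:moments}, $\E\|\bG''\|_{\HS}^2\le C\ell^2/K$. Let $\rho_j$ be as in \eqref{eq:rho2}. The projections onto the left and right singular vectors of $\bG'$ have $j$th diagonal entry at most $2\rho_j/t$. So
\[
|\bG'(j,j')|\le2K\ell^{-1}\|\bG_{JJ}\|\sqrt{\rho_j\rho_{j'}} .
\]
By \eqref{eq:moments} and \eqref{eq:rho2}, for fixed $K$ the average fourth power of the entries of $\bG'$ is tight. Hence so is the average fourth power of its $2\times2$ minors. In root mean square, these minors differ from those of $\bG_{JJ}$ by at most $C\ell^{-2}\|\bG_{JJ}\|_{\HS}\|\bG''\|_{\HS}$. This is small in probability for large $K$, uniformly in $\ell$. It follows that the mean square of the minors of $\bG_{JJ}$ tends to $0$ in probability. That mean square is a constant multiple of $\ell^{-4}\sum_{i<i'}s_i^2s_{i'}^2$, which is at least $(s_2/\ell)^4$.
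\end{proof}

\begin{lemma}\label{lem:upper}
We have $\liminf_{\eps\downarrow0}\gamma_H([-\eps,\eps])/\eps=0$.
\end{lemma}

\begin{proof}
Fix $K\ge2$ and let $(\ell,N)$ be as in Lemma~\ref{lem:rankone}. We decompose $\bG$ as in the fast multipole method of \citet{GR}. At level $k\ge0$, split the cycle $\{0,\dots,N-1\}$ into consecutive arcs of $2^k\ell$ points. Call two arcs of the same level neighbors if they are equal or adjacent. The matrix $\bG$ is tiled by \emph{near} blocks $\bG_{JJ'}$, where $J,J'$ are neighbors of level $0$, and \emph{far} blocks, where $J,J'$ are not neighbors but their parents are. Far blocks occur only when $2^k\ell\le N/4$. Each arc has at most three near and three far partners.

A near block lies in a principal submatrix indexed by an arc of $2\ell$ points. By Lemma~\ref{lem:rankone}, it has at most one singular value above $\ell/K$ with probability tending to one. By \eqref{eq:count}, the number of such singular values is bounded in $L^2$. So for large $\ell$, the block is within $\ell/K$ in norm of a matrix of expected rank at most $2$.

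For a far block of level $k$, let $w$ be the midpoint of the arc of the unit circle that corresponds to $J$. For $j\in J$ and $j'\in J'$, the ratio $\xi=(\omega^j-w)/(\omega^{j'}-w)$ has modulus at most $\sin(\pi/8)/\sin(3\pi/8)<1/2$. By Lemma~\ref{lem:G}, the matrix with entries
\[
(1-\xi^r)\bG(j,j')=(\omega^{j'}-\omega^j)\bG(j,j')\sum_{i<r}\frac{(\omega^j-w)^i}{(\omega^{j'}-w)^{i+1}}
\]
has rank at most $2r$. It is within $2^{-r}\|\bG_{JJ'}\|_{\HS}$ of the block. Choose the least $r\ge0$ for which this is at most $2^{-k}\ell/K$. By \eqref{eq:moments} for $J\cup J'$ and Jensen's inequality, $\E r\le C(k+\log K)$.

Adding up, $\bG$ is within $3\ell/K+3\sum_k2^{-k}\ell/K\le9\ell/K$ in norm of a matrix whose expected rank is at most
\[
\frac{6N}\ell+C\sum_{k\ge0}\frac N{2^k\ell}(k+\log K)\le\frac{CN\log K}\ell .
\]
This rank bounds the number of singular values of $\bA$ in $[0,\eps]$, where $\eps=K/(10\ell)$. Therefore $\gamma_H([-\eps,\eps])\le C\ell^{-1}\log K\le C\eps K^{-1}\log K$ for all large $\ell$ in the sequence. Let $\ell$ and then $K$ tend to infinity.
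\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H}]
The bound on the density is in Lemma~\ref{lem:bounded}. Smoothness away from $0$ follows from Lemmas~\ref{lem:keyH} and~\ref{lem:series} and the symmetry of $\gamma_H$. The first half of \eqref{eq:origin} is Lemma~\ref{lem:upper}. If $\gamma_H([-\eps,\eps])=o(\eps^2)$, then integration by parts makes the integral in Lemma~\ref{lem:lower} $o(\log(1/\eta))$. This proves the second half. Finally, if a version $f$ of the density were differentiable at $0$, we would have $\gamma_H([-\eps,\eps])=2f(0)\eps+o(\eps^2)$. The first half of \eqref{eq:origin} would force $f(0)=0$, contradicting the second.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Proposition~\ref{prop:extra}]
Let $\delta=1/(200k)$, and put
\[
S(x)=R(x)(1-x^2/\delta^2)^k,\qquad f(y)=S(\delta\sin(y/k)),\qquad M=\max_{\R}|f| .
\]
We may assume $M>0$. The function $f$ is even, $f(0)=R(0)$, and $f$ is a trigonometric polynomial in $y/k$ of degree at most $3k$. So $f$ has exponential type at most $3$, and $|f^{(r)}|\le3^rM$ on $\R$ by Bernstein's inequality.

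Call $y\in[0,1.4k]$ a \emph{node} if $\delta\sin(y/k)=1/n$ for an integer $n$. The points $1/n$ in $[0,\delta]$ have gaps at most $\delta^2$, and $\cos(1.4)/24>1/200$. Hence every closed subinterval of $[0,1.4k]$ of length $1/24$ contains a node. At a node $|f(y)|\le|R(1/n)|\le1$ and $y/400\le k^2/n\le y/200$.

We first bound $M$, which is a form of the interpolation estimate of \citet{CGV}. By the Bernstein--Walsh inequality,
\[
\max_{|x|\le\delta}|R|\le(2+\sqrt3)^k\max_{|x|\le\delta/2}|R|\le(16/3)^kM .
\]
Thus $|S(x)|<M$ for $0.95\delta\le|x|\le\delta$, and $|f|$ attains its maximum in $[0,1.3k]$. Comparing with a nearby node gives $M\le1+3M/24$, so $M\le2$.

Next we show that $f$ decays between the nodes. Put $b=a/400$. By hypothesis, $|f(y)|\le e^{-by}$ at the nodes in $[400,B]$. Given any $y\in[400,B/2]$, let $r=\lfloor by/(2\log4)\rfloor$. For $0\le i<r$ choose a node
\[
y_i\in\Big[y+\frac{2i}{24},\,y+\frac{2i+1}{24}\Big]\subset[y,B].
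\]
Then $|y_i-y_j|\ge|i-j|/24$ and $|y-y_i|\le(i+1)/12$. So the $i$th Lagrange basis polynomial for these nodes has modulus at most $2^{r-1}\binom r{i+1}$ at $y$. The interpolation remainder is at most $(2\cdot3^r/r!)\prod_i|y-y_i|\le2\cdot4^{-r}$. Therefore
\[
|f(y)|\le4^re^{-by}+2\cdot4^{-r}\le9e^{-by/2},\qquad 400\le y\le B/2 .
\]

Let $F=f/9$. It has exponential type at most $3$, and $|F|\le1$ on $\R$. For such a function and nonreal $w$, the Poisson inequality \citep[Chapter 6]{Boas} states that
\[
\log|F(w)|\le3|\Im w|+\frac{|\Im w|}\pi\int_{\R}\frac{\log|F(y)|}{|y-w|^2}\,dy .
\]
Put $\varrho=\frac12Be^{-32\pi/b}$. If $\varrho<400$, then $B$ is bounded in terms of $a$, and the bound $|R(0)|\le2$ suffices. Otherwise take $|w|=\varrho$ and keep only the part $\varrho\le y\le B/2$ of the integral, where $|y-w|\le2y$. We find
\[
\log|F(w)|\le|\Im w|\Big(3-\frac b{8\pi}\log\frac B{2\varrho}\Big)=-|\Im w| .
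\]
Since $\log|F|$ is subharmonic, averaging over the circle gives $|R(0)|\le9e^{-2\varrho/\pi}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
We use normalized Lebesgue measure on the unit circle. Let $F_j$ be the Hardy space function, real at the origin, whose real part is the indicator of the arc of length $2\pi/N$ centered at $\omega^j$. Put $F=\sum_j\lambda_jF_j$. Then
\[
\Re F\ge1,\qquad \|F_j\|_2^2\le2/N,\qquad \|F\|_2^2\le\frac2N\sum_j\lambda_j^2 .
\]
Let $\cK$ be the Fej\'er kernel of degree $\lfloor n/2\rfloor$, and define real numbers $h_j,\tilde h_j$ by
\[
h_j+i\tilde h_j=(\cK*\log F)(\omega^j).
\]
We have $0\le\cK\le N$, and $\cK\ge cN$ on the arc centered at $1$. Since $\log|F|\ge0$ everywhere and $\log|F|\ge\log\lambda_j$ on the $j$th arc, $h_j\ge c\log\lambda_j$. Jensen's inequality gives $h_j\le\log(N\|F\|_2)\le\log(2N\max\lambda)$.

The degree of $\cK$ is less than $N$. So Jensen's inequality also gives
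\[
\sum_j|(\cK*u)(\omega^j)|^p\le N\|u\|_p^p\qquad(p\ge1).
\]
With $u=\log|F|$, $p=4$ and $(\log|F|)^4\le C|F|^2$, this bounds $\sum_jh_j^4$. With $p=2$ and $u=\partial\log|F|/\partial\lambda_j=\Re(F_j/F)$, it bounds the derivatives.

Finally, $|\tilde h_j|\le\pi/2$, and $\cK*\log F$ has frequencies only in $[0,\lfloor n/2\rfloor]$. Extend the formula for the columns of $\bV$ to $0\le p<N$, so that $\bQ$ projects onto the frequencies $n\le p<N$. Split $\bQ=\bQ_1+\bQ_2$ according to whether $p<n+\lfloor n/2\rfloor$ or not. Then
\[
\bQ_1\diag(h-i\tilde h)\bP=0,\qquad \bQ_2\diag(h+i\tilde h)\bP=0 .
\]
Hence $\|\bQ\diag(h)\bP\|\le2\max_j|\tilde h_j|\le\pi$.
\end{proof}

\end{document}
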